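\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\W}{\mathcal W}
\newcommand{\Q}{\mathcal Q}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\chio}{\chi_{\mathrm{orb}}}

\title{Minimizing Weyl's energy in positive Yamabe class}
\author{Claude}
\date{Autonomous unpublished manuscript}

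\begin{document}
\maketitle

\begin{abstract}
\noindent We minimize the Weyl functional among conformal classes with positive Yamabe constant and positive total $Q$-curvature on a closed oriented four-manifold. The infimum is always attained, with no loss of energy, by a connected sum of Bach-flat orbifolds. It is attained by a smooth metric when the total $Q$-curvature can be made larger than half that of the sphere. The same argument gives a finiteness theorem for diffeomorphism types in which no equation is imposed on the metrics. We also prove a sharp lower bound for the self-dual Weyl energy of Bach-flat orbifolds. It follows that Gursky's inequality $\int|W^+|^2\geq\frac{4\pi^2}{3}(2\chi+3\tau)$ holds in positive Yamabe class on every smooth four-manifold except the standard $\Sp^4$, $\CPb$, $2\CPb$ and $3\CPb$.

\medskip
\noindent{\it Key Words:} Weyl Functional, Bach-flat Orbifolds, Self-Duality, Finiteness Theorems.

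\noindent{\bf MSC 2020:} 53C18, 53C21, 53C25, 58E11.
\end{abstract}

\tableofcontents

\section{Introduction}

A natural way to look for a best conformal structure on a closed, connected, oriented four-manifold $M$ is to minimize \emph{Weyl's energy}
\[
\W(g)=\W^+(g)+\W^-(g),\qquad \W^\pm(g):=\int_M|W^\pm|^2\,dV_g .
\]
Here $|W^\pm|$ is the Hilbert--Schmidt norm of $W^\pm$ as an endomorphism of $\Lambda^2_\pm$. The critical points of $\W$ are the \emph{Bach-flat} metrics. Let $R$ be the scalar curvature and $E$ the traceless Ricci tensor, and let
\[
\Q(g):=\int_M\Big(\frac{R^2}{24}-\frac{|E|^2}{2}\Big)dV_g
\]
be the total $Q$-curvature. The Gauss--Bonnet and signature formulas read
\begin{equation}\label{eq:top}
\W+\Q=8\pi^2\chi(M),\qquad \W^+-\W^-=12\pi^2\tau(M).
\end{equation}

The problem is best behaved when both $\Q(g)$ and the Yamabe constant $Y(g)$ are positive, since lowering the energy then keeps the Sobolev constant under control. This is the class $\mathcal Y_2^+$ of Chang, Gursky and Zhang \cite{CGZ}, and it contains all Einstein metrics of positive scalar curvature. As in \cite{Lai}, we call $M$ \emph{admissible} if it carries such a metric. We set
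\[
\nu(M):=\inf\{\W(g)\mid Y(g)>0\}.
\]

For the Willmore functional, the existence of minimizers comes from a compactness theorem \cite{Sim} and a strict inequality for connected sums \cite{BK}. Malchiodi and Malizia found the analogue of the second ingredient.

\begin{known}[\cite{MM1}]\label{thm:MM}
Let $(M_1,g_1)$, $(M_2,g_2)$ be closed oriented four-manifolds with $W^+_{g_1}\not\equiv0$ and $W^-_{g_2}\not\equiv0$. Then $M_1\#M_2$ has a metric of energy less than $\W(g_1)+\W(g_2)$.
\end{known}

In \cite{MM2} they treated locally conformally flat summands and some orbifolds, and they proposed to use these inequalities to minimize $\W$ on admissible manifolds. Their scheme presupposes orbifold compactness and an energy identity for suitable minimizing sequences; see also \cite{And}. Orbifold compactness is known for sequences of \emph{critical} metrics \cite{TV1,TV2,Str2}. Our first result supplies the limiting orbifolds and the energy identity for the minimization problem.

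\begin{theorem}\label{thm:min}
Let $M$ be admissible. Then $M$ is diffeomorphic to a connected sum, along a finite tree, of closed Bach-flat orbifolds $(Z_1,g_1),\dots,(Z_m,g_m)$ of positive Yamabe constant with
\[
\sum_{i=1}^m\W(g_i)=\nu(M).
\]
Each neck has cross-section $\Sp^3/\Gamma$ with
\[
2\leq|\Gamma|\leq\frac{16\pi^2}{8\pi^2\chi(M)-\nu(M)} .
\]
In particular, if $M$ has a metric with $Y>0$ and $\Q>8\pi^2$, then $\nu(M)$ is attained by a smooth Bach-flat metric on $M$.
\end{theorem}

The proof allows the manifold to vary along the minimizing sequence, which gives the following.

\begin{theorem}\label{thm:finite}
Given $q_0,\Lambda>0$, only finitely many diffeomorphism types of closed oriented four-manifolds carry a metric with $Y>0$, $\Q\geq q_0$ and $\W\leq\Lambda$. Consequently, for each $b<1$ only finitely many admissible manifolds satisfy $\beta(M):=\nu(M)/(8\pi^2\chi(M))\leq b$.
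\end{theorem}

Chang, Qing and Yang \cite{CQY} proved the first statement for Bach-flat metrics. The second answers a recent question of Lai \cite{Lai}: the values of $\beta$ can accumulate only at $1$.

\bigskip

We next identify the minimizers of low energy. Gursky \cite{Gur1} proved that if $Y(g)>0$ and $b^+(M)>0$, then
\begin{equation}\label{eq:gursky}
\W^+(g)\geq\frac{4\pi^2}{3}\big(2\chi(M)+3\tau(M)\big).
\end{equation}
By \eqref{eq:top} this is equivalent to $\W^+\geq\Q$. Without the hypothesis on $b^+$, the inequality is known when $W^+\not\equiv0$ and $g$ is Einstein \cite{GL} or has $\delta W^+=0$ \cite{Gur2}. Those proofs use a refined Kato inequality for a first order equation, which is not available for the Bach equation. The inequality nevertheless holds for all Bach-flat metrics.

\begin{theorem}\label{thm:gap}
Let $(X,g)$ be a closed oriented Bach-flat four-orbifold with $Y(g)>0$ and $W^+\not\equiv0$. Then
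\begin{equation}\label{eq:gap}
\W^+(g)\ \geq\ \frac4{15}\,\frac{Y(g)^2}{24}+\frac{11}{15}\,\Q(g)\ \geq\ \Q(g).
\end{equation}
If $X$ is a manifold, $\W^+(g)=\Q(g)$ holds exactly when $g$ is conformal to a locally K\"ahler Einstein metric.
\end{theorem}

Together, Theorems \ref{thm:min} and \ref{thm:gap} determine all the smooth manifolds on which \eqref{eq:gursky} can fail.

\begin{theorem}\label{thm:class}
Let $(M,g)$ be a closed, connected, oriented four-manifold with $Y(g)>0$ and
\begin{equation}\label{eq:pinch}
\W^+(g)<\frac{4\pi^2}{3}\big(2\chi(M)+3\tau(M)\big).
\end{equation}
Then $\nu(M)$ is attained by an anti-self-dual metric, and $M$ is diffeomorphic to $\Sp^4$, $\CPb$, $2\CPb$ or $3\CPb$. If instead the two sides of \eqref{eq:pinch} are equal and positive, then either $M$ is one of these manifolds or $g$ is conformal to a locally K\"ahler Einstein metric.
\end{theorem}

We add a few comments on the statements.

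\begin{remark}
\begin{itemize}
\item[(a)] The Page metric \cite{Page} and the Chen--LeBrun--Weber metric \cite{CLW} have $\Q\approx10.2\pi^2$ and $\Q\approx9.0\pi^2$. Hence $\nu$ is attained on $\CP\#\CPb$ and on $\CP\#2\CPb$, the two del Pezzo manifolds on which \eqref{eq:gursky} is not sharp \cite{Lai}. We do not show that those two metrics are the minimizers.
\item[(b)] When $8\pi^2\chi(M)-\nu(M)\leq8\pi^2$ and \eqref{eq:pinch} is not available, we do not exclude necks with $\Gamma\neq\{1\}$. This part of the scheme of \cite{MM2} remains open. On the other hand Singer's conjecture, which enters that scheme, is not needed.
\item[(c)] All four manifolds in Theorem \ref{thm:class} occur, since they carry anti-self-dual metrics with $Y>0$ \cite{Poon1,Poon2}. The constant is sharp even when $b_2=0$, as $(\Sp^2\times\Sp^2)/\mathbb Z_2$ shows.
\item[(d)] By Theorem \ref{thm:class}, an admissible exotic copy of $n\CP$ would have $\beta\geq\frac23,\frac56,\frac{11}{12},\frac{29}{30}$ for $n=0,1,2,3$. The standard values are $0,\frac12,\frac34,\frac9{10}$. For $n\leq1$, the results of \cite{CGY2,CGZ,Lai} give $\beta\geq\frac12+\varepsilon$ with $\varepsilon$ not explicit. Since the right-hand sides of \eqref{eq:pinch} for the two orientations add up to $\frac{16}3\pi^2\chi$, the theorem covers in particular the range $\beta<\frac23$ of \cite[Conjecture 1.2]{CGZ}.
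\end{itemize}
\end{remark}

We now describe the main ideas. For Theorem \ref{thm:min} we do not analyse the necks of a minimizing sequence. We regularize the sequence by the fourth order flows of Streets \cite{Str1} and Bour \cite{Bour}, which Bour and Lai used under hypotheses that prevent bubbling. If a bubble appears at the scale of maximal curvature, we cut it out and insert a flat cone. What remains is again a minimizing sequence, on simpler orbifolds, and we start afresh. Each step uses a definite amount of curvature, as in the bubble trees of \cite{AC,CQY}, so the process ends. The energy identity follows from the subadditivity of $\nu$.

For Theorem \ref{thm:gap} we use Gursky's modified scalar curvature $\sigma=R-2\sqrt6\,|W^+|$. The new point is the conformal gauge, which solves an \emph{obstacle problem}:
\begin{equation}\label{eq:obstacle}
|W^+|\leq1,\qquad\sigma\geq0,\qquad\sigma\,(1-|W^+|)=0 .
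\end{equation}
Two Bochner inequalities of different homogeneity then lose their weights and become $\int\sigma\leq\frac{\sqrt6}5\int|E|^2$ and $\int\sigma^2\leq4\int|E|^2$. Adding them gives \eqref{eq:gap}. In the proof we use smooth approximate solutions of \eqref{eq:obstacle}.

\medskip

Section \ref{sec:prelim} collects notation and basic facts on connected sums. In Section \ref{sec:constr} we construct the Bach-flat orbifolds, and in Section \ref{sec:gap} we prove Theorem \ref{thm:gap}. Section \ref{sec:sums} contains two gluing lemmas, and Section \ref{sec:end} completes the remaining proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and definitions}

Orbifolds are four-dimensional and oriented, and are closed and connected unless we say otherwise. They have finitely many singular points. Near a point $p$ they are modelled on $\R^4/\Gamma_p$, where $\Gamma_p\subset\mathrm{SO}(4)$ is finite and acts freely on $\Sp^3$, and tensors lift smoothly to $\R^4$. We write $|\Rm|^2=|W|^2+\frac12|E|^2+\frac1{24}R^2$ and
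\[
Y(g)=\inf_{u\neq0}\ \|u\|_4^{-2}\int_X\big(6|\nabla u|^2+Ru^2\big)\,dV_g .
\]
On an orbifold $X$ the difference $\W^+-\W^-$ does not depend on the metric, and
\begin{equation}\label{eq:GB}
\W+\Q=8\pi^2\chio(X),\qquad\chio(X):=\chi(X)-\sum_p\big(1-|\Gamma_p|^{-1}\big).
\end{equation}
We define $\nu(X)$ as for manifolds, and we put
\[
q(X):=8\pi^2\chio(X)-\nu(X)=\sup\{\Q(g)\mid Y(g)>0\}.
\]
The following facts are well known on manifolds. We include the proof because Yamabe minimizers need not exist on orbifolds.

\begin{lemma}\label{lem:Y}
If $Y(g)>0$, then $\inf_{[g]}\int R^2=Y(g)^2$, and for every $p\in X$
\begin{equation}\label{eq:QY}
\Q(g)\leq\frac{Y(g)^2}{24}\leq\frac{16\pi^2}{|\Gamma_p|}.
\end{equation}
The Yamabe constant stays positive along any smooth path of metrics that starts at $g$ and has $\Q>0$.
\end{lemma}

\begin{proof}
Cauchy--Schwarz gives $\|R\|_2\geq Y$. Normalize the volume to be one. For $2<s<4$, minimization gives $u>0$ with $\|u\|_s=1$ and $-6\Delta u+Ru=Y_su^{s-1}$, where $Y_s>0$ and $\limsup_{s\to4}Y_s\leq Y$. The metric $u^2g$ has $\int R^2=Y_s^2\int u^{2s-4}dV_g\leq Y_s^2$, because $2s-4\leq s$. This proves the first claim and, as $\Q$ is conformally invariant, the first inequality in \eqref{eq:QY}. The second follows from test functions concentrating at $p$, since $Y(\Sp^4)^2=384\pi^2$. Finally, $Y$ is continuous along the path, and $Y^2\geq24\Q$ as long as $Y>0$.
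\end{proof}

\subsection{Connected sums of orbifolds}

Let $x_i$, $i=1,2$, be charts centred at $p_i\in X_i$ with values in the same cone $\R^4/\Gamma$, where $x_1$ preserves the orientation and $x_2$ reverses it. Removing small balls and identifying annuli by $x_2=a\,x_1/|x_1|^2$ gives a \emph{connected sum} $X_1\#X_2$ with neck $\Sp^3/\Gamma$. One has
\begin{equation}\label{eq:chi}
\chio(X_1\#X_2)=\chio(X_1)+\chio(X_2)-2/|\Gamma| .
\end{equation}
A connected sum \emph{along a tree} has one orbifold for each vertex and one neck for each edge, with different necks attached at different points.

By the equivariant disc theorem, a change of chart does not affect the diffeomorphism type if its differential at $0$ lies in the identity component of the normalizer of $\Gamma$ in $\mathrm{GL}(4,\R)$. This normalizer has finitely many components. Therefore \emph{two given orbifolds have only finitely many connected sums up to diffeomorphism}. If $\Gamma=\{1\}$, the sum does not depend on the points or on the charts.

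Given metrics $g_i$ on $X_i$, we may assume that $g_i=\delta+O(|x_i|)$, after composing $x_i$ with a positive $\Gamma$-equivariant linear map. Multiply $g_i$ by a positive function equal to $|x_i|^{-2}$ near $p_i$, and put $t=-\log|x_i|$. The resulting metric $\bar g_i$ on $X_i\setminus\{p_i\}$ differs from the cylinder $\R\times\Sp^3/\Gamma$ by $O(e^{-t})$, with all derivatives. Cut off this difference in $\{T-1\leq t\leq T\}$ and join the two pieces at $t=T$. We obtain a metric $g_T$ on $X_1\#X_2$, whose geometry is bounded uniformly in $T$.

\begin{lemma}\label{lem:sum}
One has $\W^\pm(g_T)\to\W^\pm(g_1)+\W^\pm(g_2)$ as $T\to\infty$. If $Y(g_1),Y(g_2)>0$, there is $c>0$ such that for all large $T$
\begin{equation}\label{eq:coercive}
\int\big(6|\nabla u|^2+Ru^2\big)\,dV_{g_T}\geq c\,\|u\|^2_{H^1(g_T)} .
\end{equation}
In particular $\W^+-\W^-$ is additive, and $\nu(X_1\#X_2)\leq\nu(X_1)+\nu(X_2)$.
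\end{lemma}

\begin{proof}
The first claim follows from conformal invariance. For $\bar g_i$, the quadratic form in \eqref{eq:coercive} is at least $Y(g_i)\|u\|_4^2$, so it controls the $L^2$ norm on compact sets. Since $R\to6$ along the end, it controls the $H^1$ norm. The two estimates are combined by a partition $\psi_1^2+\psi_2^2=1$ with $|\nabla\psi_i|=O(1/T)$, varying in the middle half of the neck.
\end{proof}

\section{Construction of the Bach-flat orbifolds}\label{sec:constr}

In this section we prove the following result.

\begin{proposition}\label{prop:dec}
Let $X_k$ be orbifolds with a bounded number of singular points, such that
\[
\sup_k\nu(X_k)<\infty,\qquad\liminf_kq(X_k)\geq q_0>0 .
\]
Then, along a subsequence, all the $X_k$ are diffeomorphic to one connected sum, along a tree, of Bach-flat orbifolds $(Z_i,g_i)$ with $Y(g_i)>0$ and $\sum_i\W(g_i)=\nu(X_k)$.
\end{proposition}

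We pass to subsequences freely. In particular we assume that $\nu(X_k)$ and $q(X_k)$ converge.

\subsection{A regular minimizing sequence}

For $0<\alpha<1/24$ let
\[
\F_\alpha(g):=\W(g)+\alpha\int R^2\,dV_g .
\]
By \eqref{eq:GB}, this differs by a constant from the functional of \cite[\S1.2]{Bour} with parameter $24\alpha$.

\begin{known}[{\cite[Theorems 1.4, 1.5, 1.8]{Bour}}]\label{thm:flow}
For each initial metric, the negative gradient flow of $\F_\alpha$ has a smooth solution on a maximal interval $[0,T)$. If $|\Rm|\leq2$ on $[t-\frac12,t]$, then
\[
\|\nabla^l\Rm\|_2(t)\leq C(l,\alpha)\,\|\Rm\|_2(t-\tfrac12)\qquad\text{for all }l.
\]
If $T<\infty$ and the Yamabe constant has a positive lower bound along the flow, then the curvature is unbounded.
\end{known}

Bour states this for closed manifolds. Existence is obtained by the DeTurck trick, and the estimates by integration by parts and interpolation. The continuation criterion follows from the estimates and the Sobolev inequality given by the Yamabe constant. Each of these arguments applies unchanged on closed orbifolds.

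We also use Cheeger--Gromov compactness for orbifolds \cite[\S4]{KL}. Complete pointed orbifolds with uniform bounds on every $|\nabla^l\Rm|$, and with a lower bound on the volume of unit balls, subconverge smoothly.

\begin{lemma}\label{lem:limit}
There are metrics $g_k$ on $X_k$ with $Y(g_k)>0$ and
\begin{equation}\label{eq:minseq}
\W(g_k)-\nu(X_k)\to0,\qquad\int R_{g_k}^2\,dV_{g_k}-Y(g_k)^2\to0,
\end{equation}
which converge in the smooth pointed sense to a complete Bach-flat orbifold $(N,g_N)$. If $N$ is noncompact, it is scalar-flat. Moreover $\varepsilon_0\leq\int_N|\Rm|^2<\infty$, where $\varepsilon_0>0$ depends only on $q_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: almost minimizers.} Fix $\alpha$ with $384\pi^2\alpha\leq q_0/2$. Let $\mu_k$ be the infimum of $\F_\alpha$ over the metrics on $X_k$ with $Y>0$. By Lemma \ref{lem:Y}, $\mu_k\leq\nu(X_k)+384\pi^2\alpha$. Call a metric \emph{good} if $Y>0$ and $\F_\alpha\leq\mu_k+1/k$. For large $k$, good metrics satisfy
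\begin{equation}\label{eq:good}
\W\leq\nu(X_k)+384\pi^2\alpha+\frac1k,\qquad\Q\geq\frac{q_0}3,\qquad Y^2\geq8q_0,\qquad\int R^2\leq Y^2+\frac1{\alpha k}.
\end{equation}
The last inequality follows by comparison with conformal metrics. Since $\int|\Rm|^2=\W+\frac1{12}\int R^2-\Q$, their curvature is bounded in $L^2$, independently of $\alpha$ once $\alpha k\geq1$.

\emph{Step 2: smoothing.} Run the flow from a good metric. As $\F_\alpha$ decreases, $\Q$ stays positive, so the metric stays good by Lemma \ref{lem:Y}. The volume is constant, because $\F_\alpha$ is scale invariant. Since $\int R^2\geq8q_0$, the function $\kappa(t)=\max|\Rm|$ has a positive lower bound. If $T<\infty$, it is unbounded. In either case there is a first time at which $t\,\kappa(t)^2=1$.

Rescale the flow so that this time is $1$. Then $\kappa(1)=1$ and $\kappa\leq\sqrt2$ on $[\frac12,1]$. Let $g_{k,\alpha}$ be the metric at time $1$, with a base point where $|\Rm|=1$. It is good, so it satisfies $\|u\|_4\leq C(q_0)\|u\|_{H^1}$. This bounds the volume of unit balls from below in terms of $q_0$. It also turns the estimates of Theorem \ref{thm:flow} into pointwise bounds independent of $k$. Hence $g_{k,\alpha}$ subconverges to a complete orbifold $(N_\alpha,g_\alpha)$, on which $|\Rm|\leq1$ with equality at the base point.

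\emph{Step 3: the limit is critical.} Let $h$ be a compactly supported symmetric two-tensor on $N_\alpha$, and transplant it to $X_k$. For $|\epsilon|$ small, independently of $k$, the metrics $g_{k,\alpha}+\epsilon h$ have $\Q>0$, and hence $Y>0$. Thus
\[
\F_\alpha(g_{k,\alpha}+\epsilon h)\geq\F_\alpha(g_{k,\alpha})-1/k .
\]
Letting $k\to\infty$ shows that $g_\alpha$ is critical. If $B$ denotes the Bach tensor, normalized as the gradient of $\W$, this means
\[
B+2\alpha\big(\nabla^2R-(\Delta R)\,g-RE\big)=0 .
\]
The trace gives $\Delta R=0$. Since $R\in L^2$ and $N_\alpha$ is complete, $R$ is constant. So $B=2\alpha RE$. For constant $R$ this is a system $\Delta\Ric=\Rm*\Ric$, with coefficients bounded independently of $\alpha$. Elliptic estimates in harmonic coordinates now give $|\nabla^l\Rm|\leq C(l,q_0)$.

\emph{Step 4: $\alpha\to0$.} The $N_\alpha$ subconverge to a complete Bach-flat orbifold $N$ with constant scalar curvature and $\Rm\in L^2$. If $N$ is noncompact its volume is infinite, so $R=0$. At the base point $|\Rm|=1$, and the bounds on $\nabla\Rm$ and on volumes give $\varepsilon_0$. By \eqref{eq:good}, a diagonal sequence of the $g_{k,\alpha}$ converges to $N$ and satisfies \eqref{eq:minseq}.
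\end{proof}

\subsection{Removal of a bubble}

We may assume that $Y(g_k)\to Y_0$, where $Y_0^2\geq24q_0$ by \eqref{eq:QY}. Suppose that $N$ is noncompact. It has finitely many singular points, and
\begin{equation}\label{eq:sobN}
Y_0\|u\|_4^2\leq6\|\nabla u\|_2^2\qquad\text{for }u\in C_c^\infty(N).
\end{equation}

The structure of $N$ at infinity is known. A complete Bach-flat, scalar-flat orbifold with finitely many singular points, $\Rm\in L^2$ and a Sobolev inequality has finitely many ends, each asymptotically locally Euclidean (ALE) of order zero; see \cite[Theorem 3.1]{TV1} and \cite[Theorem 1.1 and \S2]{TV2}. Such ends are ALE of order $2$ by \cite{Str2,AV1}.

It follows that $N$ has a smooth conformal compactification $(\hat N,\hat g)$, with one point added for each end; compare \cite{Str2}. Indeed, inversion gives a metric of class $W^{2,s}$ for all $s<\infty$ near an added point, and a local conformal change of the same regularity makes it scalar-flat. The equation $\Delta\Ric=\Rm*\Ric$ holds weakly across the point because $\Rm\in L^s$, and the metric is smooth in harmonic coordinates. The orbifold $\hat N$ is Bach-flat. Points have zero $H^1$ capacity, so \eqref{eq:sobN} gives $Y(\hat g)\geq Y_0$.

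Let $\Gamma_1,\dots,\Gamma_r$ be the groups of the added points. On each end we use the coordinates $y=x/|x|^2$, where $x$ is a smooth chart of $\hat N$, normalized so that $\partial^l(g_N-\delta)=O(|y|^{-1-l})$.

\begin{lemma}\label{lem:cut}
One has $r=1$, and $X_k$ is diffeomorphic to a connected sum $X_k'\#\hat N$ with
\[
\nu(X_k')=\nu(X_k)-\W(\hat g)+o(1),\qquad q(X_k')=q(X_k)+\frac12\int_N|E|^2+o(1).
\]
\end{lemma}

\begin{proof}
Let $\rho=\rho_k\to\infty$ so slowly that the part of $N$ bounded by the spheres $|y|=\rho^2$ embeds in $X_k$, with $\|g_k-g_N\|_{C^2}\leq\rho^{-10}$ there. Remove from $X_k$ the part bounded by the spheres $|y|=\rho$, and fill each boundary component with the cone $\{|y|\leq\rho\}/\Gamma_e$. Call the result $X'_k$; it may be disconnected. Give it the metric $g_k'$ equal to $\delta+\eta(|y|/\rho)(g_k-\delta)$ for $|y|\leq2\rho$ and to $g_k$ elsewhere, where $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$. For each of the integrands $I=|W|^2,|E|^2,R^2$ we have
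\begin{equation}\label{eq:split}
\int_{X_k}I=\int_{X_k'}I+\int_NI+o(1).
\end{equation}

We claim that every component of $X_k'$ has Yamabe constant at least $Y_0-o(1)$. Choose $\psi_1^2+\psi_2^2=1$, where $\psi_1=1$ for $|y|\leq2\rho$, $\psi_1$ is supported in $\{|y|\leq\rho^2\}$, and $|\nabla\psi_i|\leq C/(|y|\log\rho)$. Then $\|\nabla\psi_i\|_4\to0$. Writing $G(u)=\int(6|\nabla u|^2+Ru^2)\,dV_{g_k'}$, we get
\[
G(u)\geq G(\psi_1u)+G(\psi_2u)-o(1)\|u\|_4^2 .
\]
The function $\psi_2u$ is supported where $g_k'=g_k$, so $G(\psi_2u)\geq Y(g_k)\|\psi_2u\|_4^2$. On the support of $\psi_1$, the metric is uniformly close to the flat one and $\|R\|_2=o(1)$. The flat cone $\R^4/\Gamma_e$ has Yamabe constant at least $Y(\Sp^4)/\sqrt{|\Gamma_e|}$, which is at least $Y(\hat g)\geq Y_0$ by \eqref{eq:QY}. Hence $G(\psi_1u)\geq(Y_0-o(1))\|\psi_1u\|_4^2$. Since $\|u\|_4^2\leq\|\psi_1u\|_4^2+\|\psi_2u\|_4^2$, the claim follows.

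Thus each component has $\int R^2\geq Y_0^2-o(1)$. By \eqref{eq:minseq} and \eqref{eq:split} the total is $Y_0^2+o(1)$, so $X_k'$ is connected. Next, \eqref{eq:GB}, \eqref{eq:split} and the count \eqref{eq:chi} give
\[
\Q(g_k)=\Q(g_k')+\Q(\hat g)-\sum_{e=1}^r\frac{16\pi^2}{|\Gamma_e|}+o(1).
\]
If $r\geq2$, then $\Q(g_k')\leq16\pi^2/|\Gamma_1|$ and $\Q(\hat g)\leq16\pi^2/|\Gamma_2|$ by \eqref{eq:QY}. This would give $\Q(g_k)\leq o(1)$, which is false. So $r=1$ and $X_k\cong X'_k\#\hat N$.

Finally, by Lemma \ref{lem:sum}, \eqref{eq:split} and \eqref{eq:minseq},
\[
\nu(X_k)\leq\nu(X_k')+\W(\hat g)\leq\W(g_k')+\W(\hat g)=\nu(X_k)+o(1).
\]
This is the first formula. It also shows that $\W(g'_k)-\nu(X_k')\to0$, that is, $q(X_k')-\Q(g_k')\to0$. The second formula now follows from \eqref{eq:split}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dec}]
If $N$ is compact, then $X_k\cong N$ for large $k$, $\W(g_N)=\nu(X_k)$ and $Y(g_N)=Y_0>0$, so we are done. Otherwise the sequence $X'_k$ satisfies the hypotheses of the proposition with the same $q_0$, and
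\[
\lim_k\,(\nu-q)(X_k')=\lim_k\,(\nu-q)(X_k)-\int_N|\Rm|^2\leq\lim_k\,(\nu-q)(X_k)-\varepsilon_0 .
\]
Since $\nu-q\geq-16\pi^2$, this can happen only finitely many times. By induction we may assume that the $X_k'$ are all diffeomorphic to one connected sum $X'$ of the required kind. There are finitely many connected sums of $X'$ and $\hat N$, so a subsequence of the $X_k$ has a single diffeomorphism type. The first formula of Lemma \ref{lem:cut} then reads $\nu(X_k)=\nu(X')+\W(\hat g)$.
\end{proof}

\section{Weyl energy of Bach-flat orbifolds}\label{sec:gap}

Let $\mathcal E$ be the bundle of symmetric traceless endomorphisms of $\Lambda^2_+$, whose sections we also regard as four-tensors. Define
\[
(\D U)_{ij}:=\nabla^k\nabla^lU_{kijl}+\tfrac12E^{kl}U_{kijl},
\]
symmetrized in $i,j$. We recall the standard properties of this operator; see \cite{GG}. It has injective symbol. The equation $\D U=0$ is conformally invariant if $U$ is rescaled like $W^+$, so that $|U|_{\varphi^2g}=\varphi^{-2}|U|_g$. A metric is Bach-flat exactly when $\D W^+=0$. If $W^+\equiv0$, the linearization of $W^+$ is a constant multiple of the adjoint $\D^*$.

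\subsection{Two integral inequalities}

Denote by $(j,k)$ the irreducible representation of $\mathrm{SO}(4)$ with spins $j$ and $k$. Thus $T^*=(\frac12,\frac12)$, $\Lambda^2_+=(1,0)$, $S^2_0T^*=(1,1)$ and $\mathcal E=(2,0)$. Let $\omega^\pm_i$ be orthonormal bases of $\Lambda^2_\pm\subset\mathfrak{so}(4)$. The operators $J_i^\pm=\sqrt{-1/2}\;\omega_i^\pm$ are Hermitian on complexified tensors, and $\sum_i(J_i^+)^2=j(j+1)$ on $(j,k)$.

On $T^*\otimes(j,k)$ put $P^\pm=\sum_iJ_i^\pm\otimes J_i^\pm$. The operator $P^+$ equals $j/2$ on the summands with first spin $j+\frac12$, and $-(j+1)/2$ on those with first spin $j-\frac12$. The same holds for $P^-$ with $k$ in place of $j$.

Since $P^\pm$ is skew in the factor $T^*$, the operator $\nabla^*P^\pm\nabla$ involves only commutators of derivatives. The Ricci identity gives the Weitzenb\"ock formulas (see \cite{SW})
\begin{equation}\label{eq:weitz}
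-\nabla^*P^\pm\nabla=K^\pm+\sum_{i,l}b_{il}J_i^+J_l^-,\qquad K^\pm:=\sum_{i,l}\Big(W^\pm+\frac R{12}\Big)_{il}J_i^\pm J_l^\pm .
\end{equation}
Here $b$ is the off-diagonal block of the curvature operator. On one-forms, twice the sum of the two right-hand sides is the Ricci tensor, which fixes the normalization. We will use the fact that the term in $b$ is the same for both signs.

\begin{lemma}\label{lem:bochner}
Assume that $\sigma=R-2\sqrt6\,|W^+|\geq0$ and $\D U=0$, and that either $U=W^+$ or $W^+\equiv0$. Then $\langle K^+U,U\rangle\geq\frac\sigma2|U|^2$ and
\begin{equation}\label{eq:I1}
\int|\nabla^*\nabla U+K^+U|^2\leq\int|U|^2|E|^2 .
\end{equation}
If $U=W^+$, then also
\begin{equation}\label{eq:I2}
\int\sigma|U|^2\leq\frac{\sqrt6}5\int|U|\,|E|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Choose the $\omega_i^+$ to be eigenvectors of $W^+$, with eigenvalues $\lambda_i$. If $W^+=0$, then $K^+=R/2$ on $\mathcal E$. If $U=W^+$, then $|J_1^+U|^2=2(\lambda_2-\lambda_3)^2=4|U|^2-6\lambda_1^2$, and cyclically. Hence
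\[
\langle K^+U,U\rangle=\frac R2|U|^2-6\sum_i\lambda_i^3\geq\frac R2|U|^2-\sqrt6\,|U|^3 .
\]
This proves the pointwise inequality.

We have $T^*\otimes\mathcal E=(\frac52,\frac12)\oplus(\frac32,\frac12)$. Let $V$ be the component of $\nabla U$ in the second summand $\mathcal V$, which has rank $8$. Then $P^+\nabla U=\nabla U-\frac52V$, and \eqref{eq:weitz} gives
\begin{equation}\label{eq:U}
\nabla^*\nabla U+K^+U=\tfrac52\nabla^*V .
\end{equation}

\emph{Proof of \eqref{eq:I1}.} Write $\nabla V=V_{21}+V_{20}+V_{11}+V_{10}$, with $V_{jk}$ in $(j,k)$. On these four summands $P^+-P^-$ equals $\frac12,\frac32,-\frac32,-\frac12$. Subtracting the two formulas \eqref{eq:weitz} for $V$ and integrating, we find
\begin{equation}\label{eq:V}
\int\Big(\frac12|V_{21}|^2+\frac32|V_{20}|^2-\frac32|V_{11}|^2-\frac12|V_{10}|^2+\langle(K^+-K^-)V,V\rangle\Big)=0 .
\end{equation}
We examine the last four terms.

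\textbullet\ On $\mathcal V$ one has $K^-=R/16$ and $K^+=5R/16+\sum_i\lambda_i(J^+_i)^2$. In a weight basis of spin $\frac32$, the last sum consists of two $2\times2$ blocks, with diagonal entries $\pm\frac32\lambda_3$ and off-diagonal entries $\frac{\sqrt3}2(\lambda_1-\lambda_2)$. Its eigenvalues are $\pm\sqrt{3/2}\,|W^+|$. Therefore $K^+-K^-\geq\sigma/4\geq0$.

\textbullet\ The representations $(1,0)$ and $(1,1)$ do not occur in $T^*\otimes(\frac52,\frac12)$. So $V_{10}$ and $V_{11}$ are the components of $\nabla^2U$ of these types, and they lie in $\Lambda^2_+\otimes\mathcal E$ and $S^2_0T^*\otimes\mathcal E$ respectively. By the Ricci identity, $V_{10}$ is an equivariant bilinear expression in $W^++R/12$ and $U$. Neither $\mathcal E$ nor $S^2\mathcal E$ contains $(1,0)$. Under either of our hypotheses, then, $V_{10}=0$.

\textbullet\ Let $\pi$ be the projection of $S_0^2T^*\otimes\mathcal E$ onto $(1,1)$. The equation $\D U=0$ says that $V_{11}=-\frac12\pi(E\otimes U)$. Identify $S^2_0T^*$ isometrically with $\mathrm{Hom}(\Lambda^2_-,\Lambda^2_+)$. By Schur's lemma $|\pi(E\otimes U)|^2=c\,|U\circ E|^2$, and summing over orthonormal bases gives $9=15c$. The eigenvalues of $U$ have square at most $\frac23|U|^2$. Hence
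\[
|V_{11}|^2\leq\frac14\cdot\frac35\cdot\frac23\,|U|^2|E|^2=\frac1{10}|U|^2|E|^2 .
\]

\textbullet\ The contraction $T^*\otimes\mathcal V\to\mathcal E$, composed with its adjoint, is a multiple of the identity of $\mathcal E$ with trace $\operatorname{rank}\mathcal V=8$. Thus $|\nabla^*V|^2=\frac85|V_{20}|^2$. By \eqref{eq:U},
\[
|V_{20}|^2=\frac1{10}|\nabla^*\nabla U+K^+U|^2 .
\]

Now \eqref{eq:V} gives $\int|V_{20}|^2\leq\int|V_{11}|^2$, and \eqref{eq:I1} follows.

\emph{Proof of \eqref{eq:I2}.} Pair \eqref{eq:U} with $U$ and use $|\nabla U|\geq|V|$. This gives $\int\sigma|U|^2\leq3\int|V|^2$. Let $C_{kij}=\nabla^lW^+_{kijl}$, with its full tensor norm. The same trace count gives $|C|^2=4\cdot\frac58|V|^2$, where the factor $4$ converts our norm on $\mathcal E$ into the tensor norm.

By the Bianchi identity, $C$ is up to sign the self-dual part of $\nabla_kS_{ij}-\nabla_iS_{kj}$, where $S=\frac12E+\frac R{24}g$. Pairing $\D W^+=0$ with $S$ and integrating by parts, as in \cite{CGY2}, we obtain
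\[
\int|C|^2=\frac12\Big|\int W^+_{kijl}E^{kl}E^{ij}\Big| .
\]
In a frame that diagonalizes $E$, with eigenvalues $e_1,\dots,e_4$, the last integrand is $\pm\sum_iW^+_{ii}\,(e_1+e_{i+1})^2$. Here $W^+_{ii}$ are the diagonal entries of $W^+$ in the associated basis of $\Lambda^2_+$, and $\sum_i(e_1+e_{i+1})^2=|E|^2$. Its absolute value is therefore at most $\sqrt{2/3}\,|U||E|^2$. So $\int|V|^2\leq\frac15\sqrt{2/3}\int|U||E|^2$, and \eqref{eq:I2} follows.
\end{proof}

\begin{remark}
The constants can be checked on Bach-flat K\"ahler metrics with $R>0$. There $\sigma=0$, $K^+W^+=0$ and $RE=-2(\nabla^2R)_0$. Inequality \eqref{eq:I1} is then an equality, namely $\int(\Delta R)^2=4\int|(\nabla^2R)_0|^2$, which holds because the Hessian of $R$ is Hermitian.
\end{remark}

\subsection{The conformal gauge}

\begin{lemma}\label{lem:gauge}
Let $U\not\equiv0$ be a smooth section of $\mathcal E$, and let $v$ be a smooth function such that $L=-6\Delta+R-2\sqrt6\,v$ is positive definite. For each even $p\geq2$ there is a metric $g_p=\varphi^2g$ such that, with $w=|U|_{g_p}$,
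\[
R_{g_p}=2\sqrt6\,v\varphi^{-2}+w^p,\qquad C^{-1}\leq\varphi\leq C,\qquad w^p\leq C .
\]
The constant $C$ does not depend on $p$.
\end{lemma}

\begin{proof}
With $w_0=|U|_g$, the equation to solve is
\begin{equation}\label{eq:pen}
L\varphi=\varphi^3\,(w_0/\varphi^2)^p .
\end{equation}
Its coefficients are smooth because $p$ is even. The right-hand side is at least $w_0^2/\varphi$ where $\varphi^2\leq w_0$, and at most $w_0^2/\varphi$ where $\varphi^2\geq w_0$. So a large multiple of the positive first eigenfunction of $L$ is a supersolution for all $p$. If $\zeta\geq0$ is a nonzero smooth function supported in $\{w_0>0\}$, a small multiple of $L^{-1}\zeta>0$ is a subsolution for all $p$. There is a smooth solution between the two, which gives the bounds on $\varphi$.

Consider a maximum point of $w=w_0\varphi^{-2}$. We may assume that $w\geq1$ there. Then $w_0\geq C^{-2}$ at that point, so $\Delta\log w_0$ is bounded. Hence $\Delta\varphi/\varphi\geq\Delta\log\varphi\geq\frac12\Delta\log w_0$ is bounded below, and \eqref{eq:pen} bounds $w^p$.
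\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
By \eqref{eq:QY} it suffices to prove the first inequality in \eqref{eq:gap}, and we may assume that $24\W^+<Y^2$. For small $\delta>0$, choose a smooth $v\geq|W^+|$ with $2\sqrt6\,\|v-|W^+|\|_2\leq\delta$ and $2\sqrt6\,\|v\|_2<Y$. By H\"older's inequality $L$ is positive definite. Apply Lemma \ref{lem:gauge} to $U=W^+$.

From now on we work in the metric $g_p$. Put $f=w^p$ and $\theta=\max w\leq C^{1/p}$. We have $\sigma\geq f\geq0$ and $\|\sigma-f\|_2\leq\delta$, and the volume is bounded independently of $p$.

Since $t^p(t-t^2)\leq1/p$ for all $t\geq0$, inequality \eqref{eq:I2} gives
\begin{equation}\label{eq:f1}
\int fw\leq\int\sigma w^2+\frac Cp\leq\frac{\sqrt6}5\,\theta\int|E|^2+\frac Cp .
\end{equation}
Next, $f$ is an increasing function of $|U|^2$, so
\[
\int f\langle\nabla^*\nabla U+K^+U,U\rangle=\int\Big(f|\nabla U|^2+\frac12\langle\nabla f,\nabla|U|^2\rangle+f\langle K^+U,U\rangle\Big)\geq\frac12\int f^2w^2 .
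\]
By Cauchy--Schwarz and \eqref{eq:I1}, $\|fw\|_2\leq2\|wE\|_2$. As $t^{2p}(1-t^2)\leq1/p$, we get
\begin{equation}\label{eq:f2}
\int f^2\leq4\theta^2\int|E|^2+\frac Cp .
\end{equation}
Combining \eqref{eq:f1} and \eqref{eq:f2},
\[
\|f+2\sqrt6\,w\|_2^2\leq24\W^++\Big(4\theta^2+\frac{24}5\theta\Big)\int|E|^2+\frac Cp .
\]

The norms $\|R_{g_p}\|_2$ are bounded in $p$. Let $S\geq Y$ be a limit point. Recall that $\int|E|^2=\frac1{12}\int R^2-2\Q$, and that $R$ differs from $f+2\sqrt6\,w$ by at most $\delta$ in $L^2$. Letting $p\to\infty$, we obtain
\[
(S-\delta)^2\leq24\W^++\frac{11}{15}S^2-\frac{88}5\Q .
\]
In particular $S$ stays bounded as $\delta\to0$. In the limit, $\frac4{15}Y^2\leq24\W^+-\frac{88}5\Q$, which is \eqref{eq:gap}.

If $X$ is a manifold and $\W^+=\Q$, then $\Q=Y^2/24$. A Yamabe minimizer in $[g]$ is therefore Einstein, and it satisfies $\int|W^+|^2=\int R^2/24$. By the equality case in \cite{GL}, $W^+$ is parallel and the metric is locally K\"ahler. The converse follows from the K\"ahler identity $|W^+|^2=R^2/24$.
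\end{proof}

The same argument gives the vanishing theorem that we need for gluing. On manifolds it is due, under a weaker hypothesis, to Gover and Gursky \cite{GG}.

\begin{proposition}\label{prop:unob}
If $(X,g)$ is an anti-self-dual orbifold with $Y>0$ and $\Q>0$, then $\ker\D=0$.
\end{proposition}

\begin{proof}
Suppose that $\D U=0$ and $U\not\equiv0$. Apply Lemma \ref{lem:gauge} with $v=0$, so that $R=\sigma=w^p=f$. The proof of \eqref{eq:f2} applies. It gives $S^2\leq\frac13S^2-8\Q$, which is impossible.
\end{proof}

\section{Weyl energy of connected sums}\label{sec:sums}

\subsection{Summands of opposite duality}

We need Theorem \ref{thm:MM} on orbifolds and within the positive Yamabe class. The idea and the interaction term below are those of \cite{MM1}. We give a short version of the proof in which both additions are visible.

\begin{lemma}\label{lem:strict}
Let $(X_i,g_i)$, $i=1,2$, be orbifolds with $Y(g_i)>0$, $W^+_{g_1}\not\equiv0$ and $W^-_{g_2}\not\equiv0$. Then their connected sum at smooth points satisfies $\nu(X_1\#X_2)<\W(g_1)+\W(g_2)$.
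\end{lemma}

\begin{proof}
Choose smooth points with $W^+(p_1)\neq0$ and $W^-(p_2)\neq0$, and conformal normal coordinates $x_i$ at these points. Let $W_1,W_2$ be the Weyl tensors at $p_1,p_2$, regarded as tensors on $\R^4$. Since $x_2$ reverses the orientation, both have nonzero self-dual part. As $x_2$ is rotated by $\mathrm{SO}(4)$, the product $\langle W_1,W_2\rangle$ has mean zero and does not vanish identically. So we may assume that it is positive.

Put $x_1=\sqrt a\,x$ and $x_2=\sqrt a\,x/|x|^2$. On compact subsets of $\R^4\setminus\{0\}$, the metrics $g_i$ are conformal to $g_i^a=\delta+aH_i+O(a^{3/2})$, where
\[
(H_1)_{ij}=-\tfrac13(W_1)_{kijl}x^kx^l,\qquad(H_2)_{ij}=-\tfrac13(W_2)_{kijl}\frac{x^kx^l}{|x|^4}=\tfrac16(W_2)_{kijl}\,\partial^k\partial^l\log|x| .
\]
With $\eta$ as in Lemma \ref{lem:cut}, let $\eta_1=\eta(|x|/\epsilon)$ and $\eta_2=1-\eta(\epsilon|x|)$. The metric
\[
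g=\delta+\eta_1(g_1^a-\delta)+\eta_2(g_2^a-\delta)
\]
extends to a conformal structure on $X_1\#X_2$. For fixed $\epsilon$, it has a representative that is $O(a)$-close in $C^2$ to $g_T$, where $e^{-T}=\sqrt a$. So $Y(g)>0$ for small $a$, by \eqref{eq:coercive}.

Let $\dot W$ be the linearized Weyl tensor at $\delta$. Cutting off $H_i$ changes $\int|\dot WH_i|^2$ by $O(\epsilon^4)$. Hence, as $a\to0$,
\[
\W(g)-\W(g_1)-\W(g_2)=a^2\big(2I+O(\epsilon^4)\big)+o(a^2),\qquad I=\int_{\R^4}\langle\dot W(\eta_1H_1),\dot W(\eta_2H_2)\rangle .
\]
As $\dot WH_1$ is constant, the tensor $\dot W^*\dot W(\eta_1H_1)=\dot W^*\dot W((\eta_1-1)H_1)$ is supported where $\eta_2=1$. Therefore $I$ is the distribution $\dot W^*\dot WH_2$ applied to $(\eta_1-1)H_1$. The distribution $H_2$ is transverse and traceless, and on such tensors $\dot W^*\dot W$ is a positive multiple of $\Delta^2$. Since $\Delta^2\log|x|=-8\pi^2\delta_0$, we find
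\[
I=-c\,(W_2)^{kijl}\big((W_1)_{kijl}+(W_1)_{lijk}\big)=-c'\langle W_1,W_2\rangle<0,
\]
with universal constants $c,c'>0$. It remains to choose $\epsilon$ small, and then $a$ small.
\end{proof}

\subsection{Anti-self-dual summands}

The next lemma combines Proposition \ref{prop:unob} with the gluing theory of \cite{DF,Flo,LS,KS,AV2}. We recall the argument in order to keep track of the Yamabe constant.

\begin{lemma}\label{lem:asd}
Let $(X_i,g_i)$, $i=1,2$, be anti-self-dual orbifolds with $Y(g_i)>0$ and $\Q(g_i)>0$. Then every connected sum $X_1\#X_2$ has an anti-self-dual metric with $Y>0$. Its energy is $\W(g_1)+\W(g_2)$.
\end{lemma}

\begin{proof}
We first prove the estimate
\begin{equation}\label{eq:inj}
\|U\|_{H^2}\leq C\|\D U\|_{L^2}
\end{equation}
for $g_T$, with $C$ independent of large $T$.

On the cylinder, by Fourier transform and the injectivity of the symbol, \eqref{eq:inj} holds unless $\D U=0$ has a nonzero solution $e^{\sqrt{-1}\,\xi t}u$, with $\xi\in\R$ and $u$ independent of $t$. Such a solution corresponds to a homogeneous solution on $\R^4\setminus\{0\}$ whose degree has real part $-2$. By homogeneity, $(\D U)_{ij}=c_{ij}\delta_0$ on $\R^4$ for some constants $c_{ij}$. Since $\partial^i\partial^k\partial^lU_{kijl}=0$, these constants vanish. So $U$ is smooth at the origin, and hence zero.

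It follows that \eqref{eq:inj} holds for $\bar g_i$, unless $\D$ has an $L^2$ kernel there. The $L^2$ norm of $U$ is conformally invariant, and points have zero $H^2$ capacity. An element of that kernel therefore solves $\D U=0$ on all of $X_i$, and it vanishes by Proposition \ref{prop:unob}. Cutoffs with derivatives $O(1/T)$ now give \eqref{eq:inj} for $g_T$.

By \eqref{eq:inj} and bounded geometry, $\D^*\D:H^7\to H^3$ has a uniformly bounded inverse. Identify the bundles $\Lambda^2_+$ of nearby metrics, and consider the map $h\mapsto W^+(g_T+h)$ from $H^5$ to $H^3$. Its value at $0$ is $O(e^{-T})$. Its derivative at $0$ differs by $O(e^{-T})$ from a fixed multiple of $\D^*$, and its second derivative is uniformly bounded near $0$. The contraction principle gives a zero $h=\D U$ with $\|h\|_{H^5}=O(e^{-T})$. Then $h$ is small in $C^2$, and \eqref{eq:coercive} gives $Y(g_T+h)>0$. The value of the energy follows from the additivity of $\W^+-\W^-$.
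\end{proof}

\section{Conclusion of the proofs}\label{sec:end}

We use the known classification of anti-self-dual manifolds in our class.

\begin{known}[\cite{Poon1,Poon2,KK,LeB}]\label{thm:poon}
A closed anti-self-dual four-manifold with $Y>0$ and $\Q>0$ is diffeomorphic to $n\CPb$ with $0\leq n\leq3$, where $0\CPb=\Sp^4$.
\end{known}

The cited papers assume simple connectivity, which is automatic here. By \cite{CGY1} the conformal class contains a metric of positive Ricci curvature, so the universal cover is compact. On the manifold and on its cover, Bochner's formula gives $b^+=0$, so $\chi+\tau=2$. Hence the cover is trivial, and $\Q=4\pi^2(4-n)$ with $n=b^-$. The diffeomorphism comes from the twistor space. Riemann--Roch and Hitchin's vanishing theorem give a line bundle of degree one on twistor lines with at least $4-n$ sections. A divisor of this bundle is a blow-up of the projective plane, and the twistor projection collapses one line in it to give the four-manifold.

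\begin{proof}[Proof of Theorem \ref{thm:min}]
Call a \emph{minimizing decomposition} any presentation of $M$ as a connected sum, along a tree, of Bach-flat orbifolds $(Z_i,g_i)$ with $Y(g_i)>0$ and $\sum_i\W(g_i)=\nu(M)$. One exists by Proposition \ref{prop:dec}, applied with $X_k=M$. By \eqref{eq:GB} and \eqref{eq:chi}, each minimizing decomposition satisfies
\[
q(M)=\sum_i\Q(g_i)-\sum_e\frac{16\pi^2}{|\Gamma_e|},
\]
where $e$ runs over the edges. Fix a vertex $i$, and match each other vertex $j$ with the first edge $e$ on the path from $j$ to $i$. By \eqref{eq:QY}, $\Q(g_j)\leq16\pi^2/|\Gamma_e|$. Hence
\begin{equation}\label{eq:vertex}
\Q(g_i)\geq q(M)>0\qquad\text{for every }i .
\end{equation}
Using \eqref{eq:QY} again, we get $|\Gamma_e|\leq16\pi^2/q(M)$ for every edge.

Now choose a minimizing decomposition with the fewest vertices. By \eqref{eq:vertex} and Lemma \ref{lem:asd}, two adjacent vertices cannot both be anti-self-dual, since they could be merged. Reversing the orientation, they cannot both be self-dual.

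Suppose that some edge has $\Gamma_e=\{1\}$. It divides the tree into two sides. If all the vertices on one side are locally conformally flat, that side is a single vertex. It has no singular points, because $M$ is smooth. By Theorem \ref{thm:poon} it is $\Sp^4$, and it can be deleted. This contradicts our choice, so $W$ is somewhere nonzero on each side.

Moreover both $W^+$ and $W^-$ are somewhere nonzero on the whole tree. It follows that there are vertices on opposite sides, one with $W^+\not\equiv0$ and the other with $W^-\not\equiv0$. An ordinary connected sum does not depend on the points at which it is made, so we may move the edge to join these two vertices. Lemmas \ref{lem:strict} and \ref{lem:sum} then give $\nu(M)<\sum_i\W(g_i)$, a contradiction.

Thus $|\Gamma_e|\geq2$ for every edge. If $q(M)>8\pi^2$, there is no edge, and $Z_1\cong M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
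The manifolds in question satisfy $\nu\leq\Lambda$ and $q\geq q_0$. By Proposition \ref{prop:dec}, no infinite sequence of them is pairwise non-diffeomorphic. If $M$ is admissible and $\beta(M)\leq b$, then $\chi(M)\geq1$ and
\[
8\pi^2(1-b)\chi(M)\leq q(M)\leq16\pi^2 .
\]
So $q(M)\geq8\pi^2(1-b)$ and $\nu(M)\leq16\pi^2/(1-b)$, and the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
By \eqref{eq:top}, the hypothesis \eqref{eq:pinch} says that $\W^+(g)<\Q(g)$. In particular $M$ is admissible. Take a minimizing decomposition with the fewest vertices. Since $\W^+-\W^-$ is additive and $\sum_i\W(g_i)\leq\W(g)$, we have $\sum_i\W^+(g_i)\leq\W^+(g)$. Together with \eqref{eq:vertex}, this gives
\[
\W^+(g_i)\leq\W^+(g)<\Q(g)\leq q(M)\leq\Q(g_i)\qquad\text{for every }i .
\]
By Theorem \ref{thm:gap}, every $g_i$ is anti-self-dual. No two such vertices are adjacent, so there is only one. Thus $\nu(M)$ is attained by an anti-self-dual metric with $Y>0$ and $\Q>0$, and Theorem \ref{thm:poon} identifies $M$.

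Finally, suppose that the two sides of \eqref{eq:pinch} are equal and positive, and that $M$ is not one of the four manifolds. By what we have just proved, $g$ minimizes $\W^+$ on the open set $\{Y>0\}$, so it is Bach-flat. As $\W^+(g)=\Q(g)>0$, the equality case of Theorem \ref{thm:gap} completes the proof.
\end{proof}

\end{document}
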